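# Interference fringes in the critical velocity of kink-antikink collisions in a deformed sine-Gordon model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider slow kink-antikink collisions in the sine-Gordon model deformed by a $\phi^4$ term of small strength $\epsilon$. The kinks pass through each other twice, enclosing a bubble of false vacuum for a time $T\sim(\epsilon\log\frac1\epsilon)^{-1/2}$, and the radiation from the two passages interferes. We prove for the full field equation that the critical velocity is
$$v_c=\alpha\epsilon\left[1+\sigma T^{-1/2}\cos(T+\delta)+O(\epsilon^{3/10})\right],$$
where $\alpha>0$, $\sigma>0$, $\delta$ and $T$ are given by explicit integrals. Thus $v_c$ oscillates infinitely often on the way to the integrable point. At a fixed small velocity $v$, escape and recapture alternate as $\epsilon$ is varied, and the number of alternations is at least of order $(v\log\frac1v)^{-1/4}$.

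## 1 Introduction

Kinks in 1+1 dimensions offer the simplest setting in which to ask what a collision does to a soliton. A sine-Gordon kink and antikink always separate with their original speeds. Once integrability is broken they radiate, and below a critical velocity $v_c$ they fall back and collide again. In the $\phi^4$ theory the later collisions produce resonance windows, governed by the internal mode of the kink [1].

Dorey, Gorina, Perapechka, Romańczukiewicz and Shnir [2] mapped these phenomena numerically in a model joining the two theories. Near its sine-Gordon end they found that a rebound consists of two passages separated by a bubble of false vacuum. They also saw $v_c(\epsilon)$ fall steeply to zero, and asked for an analytic description of this behaviour. Their effective model for the bubble omits radiation, so it cannot supply one.

Critical velocities and window patterns have been studied elsewhere using collective coordinates [3, 4] and energy-exchange maps, recently also for collapsing bubbles in higher dimensions [5]. The closest analytic work is the perturbation theory of Malomed [6, 7]. There a formal calculation of the radiation from a single passage gives a threshold proportional to the perturbation. Rigorous results for the field equation cover the kink-antikink pair of zero asymptotic speed while it is well separated [8], and slow collisions of repelling $\phi^6$ kinks [9]. Neither follows a pair through a collision in which the cores overlap.

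Here we answer the question of [2] to two orders, with controlled errors. The first term is linear in $\epsilon$, as [6, 7] would suggest. The second is, to our knowledge, a new effect. Waves emitted near the mass threshold in the first passage are still present at the second, and the two emissions interfere. The phase of this term varies so quickly with $\epsilon$ that $v_c$ is not monotonic in any neighbourhood of $\epsilon=0$. These oscillations need no internal mode, in contrast to the explanation proposed in [2] for those seen at $\epsilon>1.5$.

Section 2 sets up the model and computes the bubble lifetime and the emission amplitude. Section 3 states the result. It is proved in Sections 4 and 5, which treat the collision and its aftermath, and Section 6 lists what remains open.

## 2 The model

### 2.1 Model structure

The field equation is
$$\phi_{tt}-\phi_{xx}+U'(\phi)=0,\qquad U=1-\cos\phi+\epsilon P(\phi),\qquad P=\frac{\phi^2(\phi-2\pi)^2}{8\pi^2}-(1-\cos\phi).\tag{2.1}$$
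The true vacua $0$ and $2\pi$ have unit mass, and there is a false vacuum near $-2\pi$. The kink $\phi_K$, centred at the origin, has mass
$$M=8+\epsilon\int P(4\arctan e^x)\,dx+O(\epsilon^2).$$

Throughout, $\epsilon>0$ is small and $\Lambda=\log(1/\epsilon)$. The symbols $\lesssim$ and $\asymp$ hide constants independent of $\epsilon$, and $\tilde O$ also hides a fixed power of $\Lambda$. Solutions are even in $x$. We write $\boldsymbol\phi=(\phi,\phi_t)$ and denote the energy by $E$. For pairs $z=(\eta,p)$ we use
$$\|z\|^2=\int(\eta_x^2+\eta^2+p^2)\,dx,\qquad \Omega(z,\tilde z)=\int(\eta\tilde p-p\tilde\eta)\,dx .$$
For single functions, norms and inner products are those of $L^2$.

A well separated pair is described by
$$S_a=\phi_K(x+a)-\phi_K(x-a),\qquad Y(a,V)=(S_a,\,V\partial_aS_a).$$
Let $2M+W(a)$ be the static energy of $S_a$, and put $\mathcal E(\phi)=-\phi_{xx}+U'(\phi)$. We use the following standard facts for large $a$ (see [8, §2]):

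- $W'(a)\asymp-W(a)\asymp e^{-2a}$ and $\|\partial_aS_a\|^2=2M+O(ae^{-2a})$.
- $\mathcal E(S_a)$ and its $a$-derivative are $O(ae^{-2a})$ in $L^2$.
- The Hessian of the energy at $S_a$ is coercive on even functions orthogonal to $\partial_aS_a$.

The constants are uniform, because $\phi_K$ depends smoothly on $\epsilon$ and its zero mode stays isolated.

A state near this family can be written uniquely as $\boldsymbol\phi=Y(a,V)+z$, with both components of $z=(\eta,p)$ orthogonal to $\partial_aS_a$. Then $\dot a=V(1+O(\|z\|))$ and
$$E-2M=\tfrac12\|\partial_aS_a\|^2V^2+W(a)+\mathcal Q+O(ae^{-2a}\|z\|),\qquad \mathcal Q\asymp\|z\|^2.\tag{2.2}$$

### 2.2 Effective model

The even kink-antikink and breather solutions of the sine-Gordon equation form a single family,
$$\Phi=4\arctan\frac{\sinh y}{\cosh\gamma x},\qquad \gamma^2=\nu^2+\tanh^2y .$$
Time evolution acts on it by the vector field
$$\nabla=\nu\,\partial_y-\tanh y\,\operatorname{sech}^2y\;\partial_\nu .$$
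The state $X(y,\nu)=(\Phi,\nabla\Phi)$ has sine-Gordon energy $E_0=16\gamma$, and is a breather if $\gamma<1$. Hamilton's equations read $\Omega(\nabla X,\cdot)=dE_0$, so $\Omega(\partial_yX,\partial_\nu X)=16/\gamma$.

By scaling, $\int P(\Phi)\,dx=w(y)/\gamma$ for a function $w$ with $2M=16+\epsilon w(\infty)+O(\epsilon^2)$. We have
$$w(y)-w(\infty)=\big(16\pi^2|y|-168\,\zeta(3)\big)\mathbf 1_{y<0}+O\big((1+|y|)e^{-2|y|}\big),\tag{2.3}$$
and this may be differentiated for $y\neq0$.

To see this, note that for $\gamma=1$ and $y>0$ the field $\Phi$ is exactly the undeformed $S_y$. The two kinks therefore contribute additively up to the stated error. For $y<0$ use $P(-\phi)-P(\phi)=\phi^3/\pi$ and, for the undeformed kink,
$$\int(\phi_K^3-8\pi^3\mathbf 1_{x>0})\,dx=-3\pi\int\phi_K(2\pi-\phi_K)\,dx=-84\pi\zeta(3).$$
The constant $168\zeta(3)=201.946$ agrees with the sum $188.52+13.426$ of two constants found numerically in [2].

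For $y\le0$ define
$$G(y)=\operatorname{sech}^2y+\epsilon\big(2\pi^2y+21\zeta(3)\big),\qquad T(\epsilon)=2\int_{-y_*}^0\frac{dy}{\sqrt{G(y)}},\tag{2.4}$$
where $-y_*$ is the unique zero of $G$. This will be the lifetime of the bubble. With $y_1=21\zeta(3)/2\pi^2$ we have $2\pi^2\epsilon(y_*-y_1)=\operatorname{sech}^2y_*$ and
$$T=2\cosh y_*\int_0^{y_*}\Big[\frac{\cosh^2y_*}{\cosh^2(y_*-r)}-1+\frac r{y_*-y_1}\Big]^{-1/2}dr .$$
As $y_*\to\infty$, dominated convergence shows that the integral tends to $\pi/2$ and its $y_*$-derivative to zero. Hence
$$T\sim(\epsilon\Lambda)^{-1/2},\qquad \frac{d\log T}{d\log\epsilon}\to-\frac12 .\tag{2.5}$$

### 2.3 Small perturbations of the colliding pair

Put $c=\cos(\Phi/2)$, $\ell=\log(\cosh^2\gamma x+\sinh^2y)$ and $\Box=\partial_t^2-\partial_x^2$. Along a sine-Gordon trajectory, differentiation gives
$$c_x=(1-c)\ell_x,\quad c_t=-(1+c)\ell_t,\quad \Box\ell=c^2-1,\quad \Box c+2\ell_{xx}=2(1-c^2)(c+\gamma^2).$$
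Substitution of a plane wave shows that these four identities are the conditions for
$$\mathcal Du=-u_{xx}+\ell_xu_x+\ell_tu_t+(1-\gamma^2-c)u$$
to solve $(\Box+\cos\Phi)\mathcal Du=0$ whenever $(\Box+1)u=0$. The resulting modes are the squared eigenfunctions of soliton perturbation theory [7, 10]. We need their completeness with uniform bounds.

Regard $\mathcal D$ as a matrix of differential operators in $x$, sending $(u,u_t)$ to $(\mathcal Du,\partial_t\mathcal Du)$. Set $\mathcal B=\mathcal D(1-\partial_x^2)^{-1}$, and let a star denote the adjoint with respect to $\Omega$. For $|y|\le\Lambda$ and $|\gamma-1|\le\frac12$, the operators $\mathcal B$ and $\mathcal B^*$ are uniformly bounded. Their derivatives in $(y,\nu)$, like those of $X$, are $\tilde O(1)$.

Define $\mathcal A(\eta,p)=(p,\eta_{xx}-\eta\cos\Phi)$ and $\mathcal A_0(\eta,p)=(p,\eta_{xx}-\eta)$. The adjoint of the intertwining property is
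$$\mathcal A_0\mathcal B^*=\mathcal B^*\mathcal A+\nabla\mathcal B^* ,\tag{2.6}$$
so $\mathcal B^*$ maps linearised solutions to free ones.

**Lemma 1.** *The operator $\mathcal B^*$ annihilates $\partial_yX$ and $\partial_\nu X$, and*
$$\mathcal B^*\mathcal B=\mathcal M:=(\gamma^2-\partial_x^2)^2(1-\partial_x^2)^{-2}.$$
*Every even $Z$ which is $\Omega$-orthogonal to both tangent vectors satisfies $Z=\mathcal B\mathcal M^{-1}\mathcal B^*Z$.*

*Proof.* By analyticity in $(y,\nu)$, it suffices to prove the first two claims for breathers. A nonzero localised free wave disperses, so it cannot return to a multiple of itself after one breather period. Hence $\mathcal B^*\nabla X=0$. The derivative of the breather with respect to $\gamma$ changes over one period by a multiple of $\nabla X$, so its image vanishes too.

The operator $\mathcal D^*\mathcal D-(\gamma^2-\partial_x^2)^2$ preserves free solutions. Its coefficients are periodic in $t$ and decay exponentially in $x$. By the same argument it annihilates every plane wave, and so is zero.

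Finally, $\mathcal B$ differs by a compact operator from $-(\partial_x-\gamma\tanh\gamma x)^2(1-\partial_x^2)^{-1}$ acting on each component. The first-order factor is injective, with cokernel spanned by $\operatorname{sech}\gamma x$. Thus $\mathcal B$ has index $-2$ on even pairs. It is injective, and its range lies in the $\Omega$-complement of the tangent plane. That complement has codimension two, so it equals the range. ∎

### 2.4 The emission amplitude

With $\omega=\sqrt{1+k^2}$, the operator $\mathcal B$ sends $e^{i(kx-\omega t)}$ to $e^{-i\omega t}\Psi_k$, where
$$\Psi_k=\omega^{-2}e^{ikx}\big[\omega^2-\gamma^2-c+i(k\ell_x-\omega\ell_t)\big].\tag{2.7}$$
A very slow passage is close to the solution $Q=4\arctan(t/\cosh x)$, which has $\gamma=1$. On this background define
$$J(k)=-\frac1{\omega^2}\iint e^{i\omega t}\,\partial_t^2\big[P'(Q)\overline{\Psi_k}\big]\,dx\,dt .\tag{2.8}$$
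The integral converges absolutely. The time-reversed passage has amplitude $\overline{J(k)}$.

To evaluate $J$, put $t=ir\cosh x$, wrap the contour around the cut $r\ge1$, and remove the two time derivatives by integrating by parts. The $x$-integral follows from $\int e^{-ikx-\omega r\cosh x}dx=2K_{ik}(\omega r)$, where $K$ is the modified Bessel function. The result is $J=-\frac12\oint P'(Q)H_k\,dQ$, with
$$\omega^2H_k=2\Big(\omega r+\frac{k^2}{\omega r}\Big)K_{ik}(\omega r)-(\omega^2r^2+1-k^2)K_{ik}'(\omega r).$$
One more integration by parts gives $J=-\frac12\oint P(Q)\mu_k\,dr$, where
$$\mu_k=-\partial_rH_k=(r^2-1)\Big(\omega-\frac{k^2}{\omega r^2}\Big)K_{ik}(\omega r)-\Big(r+\frac1r\Big)K_{ik}'(\omega r).$$

On the two sides of the cut $Q=\pm2\pi+2iL$, with $L=\log\frac{r+1}{r-1}$. The term $\cos Q$ has no jump. Its double pole at $r=1$ contributes a multiple of $\mu_k(1)+\mu_k'(1)$, which vanishes by Bessel's equation. The jump of the quartic term leaves
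$$J(k)=-4\int_1^\infty\Big[3L^2-\pi^2+\frac i\pi L(3\pi^2-2L^2)\Big]\mu_k(r)\,dr .\tag{2.9}$$
In particular $J$ is an even Schwartz function.

The fringes depend on the fact that $J(0)\ne0$. For $r\ge1$ we have $K_0<K_1<2K_0$, so
$$e^{2r}\mu_0=e^{2r}\big[(r^2-1)K_0+(r+r^{-1})K_1\big]$$
is positive and increasing. The function $g=L(3\pi^2-2L^2)$ changes sign once, from negative to positive as $r$ increases, at $L_0=\pi\sqrt{3/2}$. It is therefore enough to show that $\int_1^\infty g\,e^{-2(r-1)}dr>0$.

For $L>L_0$ we have $|dr/dL|<2.1e^{-L}$, so the negative part is at most
$$2.1\,e^{-L_0}(6\pi^2+12L_0+12)<6.$$
On $1.11\le r\le2.16$ we have $1<L<3$ and $g>27$, which contributes more than $13.5(e^{-0.22}-e^{-2.32})>9$. Hence $\operatorname{Im}J(0)<0$.

## 3 Methods and overall results

As in [2], and up to the symmetry $\phi\to2\pi-\phi$, we start from superposed boosted kinks. The initial data are the value and time derivative at $t=0$ of
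$$\phi_K\Big(\frac{x+x_0-vt}{\sqrt{1-v^2}}\Big)-\phi_K\Big(\frac{x-x_0+vt}{\sqrt{1-v^2}}\Big).$$
Define
$$\alpha^2=\frac1{16\pi}\int_{\mathbb R}|J|^2dk,\qquad \sigma=\sqrt{\frac\pi2}\,\frac{|J(0)|^2}{\int_{\mathbb R}|J|^2dk},\qquad \delta=\frac\pi4+2\arg J(0),$$
so that $\alpha,\sigma>0$. With $T=T(\epsilon)$ given by (2.4), put
$$v_*(\epsilon)=\alpha\epsilon\Big[1+\frac{\sigma}{\sqrt T}\cos(T+\delta)\Big].\tag{3.1}$$

**Theorem.** *Fix $\kappa>\max(\alpha,1/\alpha)$. For all sufficiently small $\epsilon$, all $x_0\ge\Lambda^2$ and all $v\in[\epsilon/\kappa,\kappa\epsilon]$, the following hold.*

1. *The field at the origin goes from near $2\pi$ to near $-2\pi$ and back. The two passages are separated by a time $T+\tilde O(\epsilon^{1/2})$.*
2. *If $v\le v_*-\epsilon^{1.3}$, the outgoing kinks are recaptured: they turn round and collide again.*
3. *If $v\ge v_*+\epsilon^{1.3}$, they escape for ever. They pass $a=\Lambda^2$ with speed $(1+o(1))\sqrt{v^2-v_*^2}$, and their speed never afterwards falls below $1-o(1)$ times this value.*

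Any velocity $v_c$ in this range at which the outcome changes therefore lies within $\epsilon^{1.3}$ of $v_*$. By (2.5) the oscillating term in (3.1) has amplitude of order $\epsilon^{5/4}\Lambda^{1/4}$, which is much larger than this uncertainty.

The proof uses two descriptions of the field, matched at
$$a_0=\tfrac23\Lambda .$$
For $a>a_0$ we expand about the exact kinks $Y(a,V)$. For the rest of the motion, which lasts a time of order $\epsilon^{-2/3}$, we expand about $X(y,\nu)$. At $a_0$ both descriptions have errors close to $\epsilon^{4/3}$.

## 4 The first stage: formation and collapse of the bubble

### 4.1 Well separated kinks

We use the corrected momentum of [8]. Let $\chi_0$ be smooth, odd and nondecreasing, with $\chi_0(x)=1$ for $x\ge1$. With $\chi=\chi_0(100x/a)$, define
$$q=\langle\phi_t,\partial_aS_a-\chi\eta_x\rangle,\qquad E_p=\frac{q^2}{4M}+W(a),\qquad R=E-2M-E_p+\epsilon^{2.64}.$$

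**Lemma 2.** *Let $\phi$ solve (2.1) with an extra source of norm $O(\epsilon^3)$, for a time at most $\epsilon^{-1.2}$. Suppose that $|E-2M|\lesssim\epsilon^2$, that $a_0-1\le a\le\Lambda^2$, and that $q$ changes sign at most once. Then*
$$R\asymp\|z\|^2+\epsilon^{2.64},\qquad \dot q=-W'(a)+O(R/a),$$
*and $R$ grows by at most a fixed power of $\Lambda$.*

*Proof.* By (2.2), $V^2+\|z\|^2+e^{-2a}\lesssim\epsilon^{4/3}$. Both $q-2MV$ and $q-2M\dot a$ are
$$O\big(|V|\|z\|+\|z\|^2+|V|ae^{-2a}\big).\tag{4.1}$$
Together with (2.2), this gives the estimate for $R$.

Put $h=(\partial_a+\chi\partial_x)S_a$ and $h_1=(\partial_a+\chi\partial_x)\partial_aS_a$. Both are $O(e^{-0.99a})=O(\epsilon^{0.66})$ in $L^2\cap L^\infty$, and $\langle h_1,\partial_aS_a\rangle=O(\epsilon^{1.32})$. Differentiation gives
$$\dot q=N(\eta)+\dot a\langle\phi_t,h_1\rangle+\tfrac12\!\int\!\chi_x\phi_t^2\,dx-\langle\phi_t,\chi_t\eta_x\rangle+O(\epsilon^3),$$
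where
$$N=-\langle\mathcal E(\phi),\partial_aS_a-\chi\eta_x\rangle=-\langle\mathcal E(\phi),h\rangle+\int\chi_x\big(\tfrac12\phi_x^2-U(\phi)\big)dx .$$

The first form of $N$ shows that $N(0)=-W'(a)$ and that its linear term is $O(ae^{-2a}\|z\|)$. The second shows that the remainder is $O(\|z\|^2/a)$. Inserting $\phi_t=V\partial_aS_a+p$, the other terms in $\dot q$ are $O(\|z\|^2/a)+\tilde O(V^2\epsilon^{1.32}+\epsilon^3)$. This proves the equation for $\dot q$.

That equation, (4.1) and $|\dot E|\lesssim\epsilon^3(|V|+\|z\|)$ imply
$$|\dot R|\lesssim\big(|V|/a+\epsilon^{4/3}\big)R .$$
Since $q$ changes sign at most once, (4.1) gives $\int|V|a^{-1}dt\lesssim\log\Lambda$. Gronwall's inequality completes the proof. ∎

### 4.2 The approach

We first remove the dependence on $x_0$. While $a\ge\Lambda^2$, take instead $\chi=\chi_0(2x/a)$ and set
$$\Pi=-\int\chi\phi_t\phi_x\,dx,\qquad \bar v=\frac{\Pi}{\sqrt{4M^2+\Pi^2}},\qquad R_0=E-\sqrt{4M^2+\Pi^2}.$$
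By (2.2), $\Pi=2MV+O(\epsilon^2)$. Completing a square gives
$$R_0\ge\tfrac12\|\phi_t+\bar v\chi\phi_x\|^2+\int\big[\tfrac12(1-\bar v^2)\phi_x^2+U\big]dx-2M\sqrt{1-\bar v^2}.$$

After rescaling $x$, (2.2) shows that $R_0+Ce^{-a}$ controls the squared distance to a boosted pair. It therefore controls the energy in $|x|\le a/2$. Local conservation of momentum then gives
$$|\dot R_0|=|\bar v\dot\Pi|\lesssim|\bar v|\,(R_0+Ce^{-a})/a .$$
Initially $R_0=O(e^{-x_0})$, and both $\bar v$ and $\dot a$ equal $-v(1+o(1))$ as long as $|R_0|\ll v^2$. Integrating in $a$ gives $|R_0|\lesssim e^{-a/2}$. Thus $\|z\|=O(v^2)$ when $a=\Lambda^2$.

From there Lemma 2 applies, with $E_p=Mv^2+\tilde O(\epsilon^{2.64})$. The kinks reach $a_0$ in a time $\tilde O(1/\epsilon)$, with
$$V\asymp-\epsilon^{2/3},\qquad \|z\|=\tilde O(\epsilon^{1.32}).\tag{4.2}$$

### 4.3 The false vacuum bubble

Now write $\boldsymbol\phi=X(y,\nu)+Z$, choosing $(y,\nu)$ by the implicit function theorem so that $Z$ is $\Omega$-orthogonal to the tangent plane. Define
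$$f=\mathcal B^*\big(0,P'(\Phi)\big),\qquad \rho=\mathcal B^*Z-\epsilon\mathcal A_0^{-1}f-\epsilon\mathcal A_0^{-2}\nabla f .$$

The subtractions remove the static deformation of the kinks. Precisely, if $y=a_0+O(1)$ and $|\nu|\lesssim\epsilon^{2/3}$, then
$$\rho=\mathcal B^*\big(\boldsymbol\phi-Y(y,\nu)\big)+\tilde O(\epsilon^{4/3}).\tag{4.3}$$
Indeed $Y-X=\tilde O(\epsilon)$, and its second component is $\tilde O(\epsilon^{5/3})$. Both profiles solve their static equations up to $\tilde O(\epsilon^{4/3})$, so
$$\mathcal A(Y-X)=\epsilon\big(0,P'(\Phi)\big)+\tilde O(\epsilon^{4/3}).$$
Each $\nabla$ costs a factor $\tilde O(\epsilon^{2/3})$ here, and (2.6) gives (4.3).

The tangent vectors of $X$ and $Y$ agree up to $\tilde O(\epsilon^{2/3})$ in this region, and $(y,\nu)=(a,V)+\tilde O(\epsilon)$. Hence (4.2), (4.3) and Lemma 1 give $\rho=\tilde O(\epsilon^{1.32})$ on entry.

Assume for the moment that $\|Z\|\le\epsilon\Lambda^n$ for a fixed large $n$. With $\xi=(\dot y-\nabla y,\dot\nu-\nabla\nu)$, the field equation becomes
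$$\dot Z=\mathcal AZ-\xi\cdot\partial X-\epsilon\big(0,P'(\Phi)\big)+\tilde O(\epsilon^2).$$
The linearised flow preserves $\Omega$ and maps tangent vectors to tangent vectors. The term $\mathcal AZ$ therefore cancels when the orthogonality conditions are differentiated. What remains says that $\xi$ is the Hamiltonian vector field of $\epsilon w/\gamma$, up to $\tilde O(\epsilon^2)$:
$$\begin{aligned}\dot y&=\nu\,(1+\tilde O(\epsilon))+\tilde O(\epsilon^2),\\ \dot\nu&=-\tanh y\operatorname{sech}^2y-\tfrac{\epsilon}{16}w'(y)+\tilde O(\epsilon\operatorname{sech}^2y+\epsilon^2).\end{aligned}\tag{4.4}$$
Since $dE_0(Z)=\Omega(\nabla X,Z)=0$, we also have $E=16\gamma+\epsilon w/\gamma+\tilde O(\epsilon^2)$. With $E=2M+O(\epsilon^2)$ this gives
$$\nu^2=\operatorname{sech}^2y-\tfrac\epsilon8\big(w(y)-w(\infty)\big)+\tilde O(\epsilon^2).\tag{4.5}$$

For $-1\le y\le a_0$ these equations give $|\dot y|=(1+\tilde O(\epsilon^{2/3}))\operatorname{sech}y$. This range is crossed in a time $O(\epsilon^{-2/3})$.

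For $y\le-1$ we have $G'\asymp\operatorname{sech}^2y+\epsilon$ and $|G''|\lesssim G'$. By (2.3), equations (4.4) and (4.5) become
$$2\dot\nu=G'(y)\,(1+\tilde O(\epsilon)),\qquad y=G^{-1}(\nu^2)+\tilde O(\epsilon).$$
So $\nu$ increases, and $y$ turns round near $-y_*>-\Lambda$. Using $\nu$ as the parameter, the time spent in $y\le-1$ is
$$(1+\tilde O(\epsilon))\int\frac{2\,d\nu}{G'(G^{-1}(\nu^2))}=(1+\tilde O(\epsilon))\,2\int_{-y_*}^{-1}\frac{dy}{\sqrt G}.$$
On $-1\le y\le0$ we have $|\dot y|=\sqrt G+\tilde O(\epsilon)$. Thus $y$ vanishes at two times $t_1<t_2$ with
$$t_2-t_1=T+\tilde O(\epsilon^{1/2}),\tag{4.6}$$
and it returns to $a_0$ at a time $t_f$ with $t_f-t_2\asymp\epsilon^{-2/3}$.

It remains to justify the assumption on $Z$. Lemma 1 and (2.6) give
$$\dot\rho=\mathcal A_0\rho-\epsilon\mathcal A_0^{-2}\nabla^2f+\tilde O(\epsilon^2).\tag{4.7}$$
The free flow is an isometry, and $\nabla^2f=\tilde O(\nu^2+\operatorname{sech}^2y)$ has time integral $\tilde O(1)$. The last term contributes only $\tilde O(\epsilon^{4/3})$. Hence $\rho$ and, by Lemma 1, $Z$ are bounded by $\epsilon\Lambda^{n_0}$, with $n_0$ independent of $n$. Taking $n>n_0$ closes the argument and proves part 1 of the theorem.

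The conclusions (4.4)–(4.6) needed only $\rho=\tilde O(\epsilon)$ on entry. We will use this in Section 5.2.

### 4.4 The two bursts of radiation

For $|t-t_j|\le\epsilon^{-1/3}$, equations (4.4) and (4.5) show that
$$\sinh y=\pm(t-t_j),\qquad \nu=\pm\operatorname{sech}y,$$
with relative errors $\tilde O(\epsilon^{1/3})$. The sign is negative at $t_1$ and positive at $t_2$. In these intervals $\nabla^2f$ differs from its value on the corresponding copy of $Q$ by $\tilde O(\epsilon^{1/3})/(1+(t-t_j)^2)$.

Outside them, the time integral of $\nu^2+\operatorname{sech}^2y$ is $\tilde O(\epsilon^{1/3})$. This follows from (4.5), using $|\dot y|\asymp\operatorname{sech}y$ for $y>0$ and $\dot\nu\gtrsim\operatorname{sech}^2y$ for $y<0$. The tails of (2.8) obey the same bound.

Describe a pair $(\eta,p)$ by its amplitude $\hat p-i\omega\hat\eta$, where $\hat\eta=\int e^{-ikx}\eta\,dx$. Its free energy is $\frac1{4\pi}\int|\hat p-i\omega\hat\eta|^2dk$. On amplitudes $\mathcal A_0$ acts as $-i\omega$, and $f$ has amplitude $\int P'(\Phi)\overline{\Psi_k}\,dx$.

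Integrating (4.7), we find that $\rho(t_f)$ is within $\tilde O(\epsilon^{1.32})$ of the free wave with amplitude
$$\beta(k,t)=-\epsilon\Big[e^{-i\omega(t-t_1)}\,\overline{J(k)}+e^{-i\omega(t-t_2)}J(k)\Big].\tag{4.8}$$
The energy of this wave is
$$E_{\rm rad}=\frac{\epsilon^2}{2\pi}\int\Big(|J|^2+\operatorname{Re}\big[J^2e^{i\omega(t_2-t_1)}\big]\Big)dk .$$
The second term has a single stationary point, at $k=0$. By stationary phase and (4.6),
$$E_{\rm rad}=\frac{\epsilon^2}{2\pi}\Big[\int|J|^2dk+\sqrt{\frac{2\pi}T}\,|J(0)|^2\cos(T+\delta)+\tilde O(\epsilon^{3/4})\Big]=8v_*^2+\tilde O(\epsilon^{5/2}).\tag{4.9}$$

## 5 The second stage: escape or recapture

### 5.1 Energy balance

Put $k_0=\epsilon^{0.32}$. Use a smooth cutoff to split the wave (4.8) into $\rho_1$, supported in $|k|\le2k_0$, and $\rho_2$, supported in $|k|\ge k_0$. Then $\|\rho_1\|^2\lesssim\epsilon^{2.32}$. By (4.3) and Lemma 1, after absorbing a tangent vector of size $\tilde O(\epsilon)$ into the parameters,
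$$\boldsymbol\phi(t_f)=Y(a,V)+\mathcal B\rho_1+\mathcal B\rho_2+\tilde O(\epsilon^{1.32}),$$
with $a=a_0+\tilde O(\epsilon)$ and $V\asymp\epsilon^{2/3}$.

The wave $\rho_2$ has already left the kinks. Consider its $k>0$ part in the region $x<\frac14k_0(t-t_2)$, for $t\ge t_f$. Each integration by parts in $k$ gains a factor
$$\big[k_0\big(|x|+k_0(t-t_2)\big)\big]^{-1}\lesssim\epsilon^{0.02}.$$
This part and its derivatives are therefore smaller there than any power of $\epsilon$. The $k<0$ part is its mirror image.

Far from the kinks, (2.7) reduces to $(k\pm i\gamma)^2\omega^{-2}e^{ikx}$ for $x\gtrless0$. Let $\boldsymbol u=(u,u_t)$ be the free wave whose amplitude is that of $\rho_2$ times the phase factor $(|k|+i)^2/\omega^2$. At time $t_f$,
$$\mathcal B\rho_2=\boldsymbol u+\tilde O(\epsilon^2),\qquad \mathcal B\mathcal A_0\rho_2=\mathcal A_0\boldsymbol u+\tilde O(\epsilon^2).$$
The inner product of pairs is $\Omega(\mathcal A_0\,\cdot,\cdot)$, so Lemma 1 gives
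$$\langle\boldsymbol u,\mathcal B\rho_1\rangle=\langle\rho_2,\rho_1\rangle+\tilde O(\epsilon^3)=O(\epsilon^{2.32}).$$
Also $\frac12\|\boldsymbol u\|^2=E_{\rm rad}+O(\epsilon^{2.32})$.

Now set $\tilde\phi=\phi-u$, and denote its energy and remainder by $\tilde E$ and $\tilde z$. Expanding the energy of $\tilde\phi+u$, and using $E=2M+Mv^2+O(\epsilon^4)$ and (4.9), we obtain at $t_f$
$$\tilde E-2M=8(v^2-v_*^2)+\tilde O(\epsilon^{2.32}),\qquad \|\tilde z\|^2=\tilde O(\epsilon^{2.32}).\tag{5.1}$$

The field $\tilde\phi$ solves (2.1) with source $U'(\tilde\phi)+u-U'(\tilde\phi+u)$. The kinks move much more slowly than $k_0$. Wherever $u$ is not negligible, both $u$ and $\tilde\phi$ are therefore $O(\epsilon)$, as long as $\|\tilde z\|\lesssim\epsilon$. Since $U'(\phi)=\phi+O(\epsilon\phi^2+|\phi|^3)$ near zero, the source has norm $O(\epsilon^3)$.

### 5.2 The two outcomes

Apply Lemma 2 to $\tilde\phi$. For as long as its hypotheses hold, (5.1) persists and
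$$E_p=8(v^2-v_*^2)+\tilde O(\epsilon^{2.32}),\qquad \dot q=-W'(a)+\tilde O(\epsilon^{2.32}).$$

Suppose that $v\le v_*-\epsilon^{1.3}$. Then $-E_p\gtrsim\epsilon^{2.3}$, and $W'\asymp-W\asymp q^2+|E_p|$ dominates the error. Thus
$$-\dot q\asymp q^2+|E_p| .$$
The momentum changes sign exactly once, $a$ stays $O(\Lambda)$, and the kinks are back at $a_0$ within a time $O(\epsilon^{-1.15})$. The hypotheses of Lemma 2 hold throughout.

On their return $V\asymp-\epsilon^{2/3}$ and $\boldsymbol\phi=Y+O(\epsilon)$. By the last remark of Section 4.3 they pass through each other again. This proves part 2.

Suppose instead that $v\ge v_*+\epsilon^{1.3}$. Then $E_p\gtrsim\epsilon^{2.3}$, so $q\ge\sqrt{4ME_p}$ remains positive. Within a time $\tilde O(\epsilon^{-1.15})$ the kinks reach $a=\Lambda^2$, with velocity
$$V_0=(1+o(1))\sqrt{v^2-v_*^2}\gtrsim\epsilon^{1.15}.$$

### 5.3 Escape for all time

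We must still exclude that radiation left between the kinks slowly pulls them back. We use a localised conservation law, in the spirit of the monotonicity formulae of [11], and place the cutoff where the energy density is low.

Shift time so that $b:=V_0t$ equals $\Lambda^2$ when $a=\Lambda^2$, and put $\lambda=\sqrt b$. Consider the maximal interval on which $V\ge\frac34V_0$. There $a\ge\frac23b$, and (2.2) gives $\|z\|+V\lesssim\epsilon$. In particular the energy in $|x|\le0.6\,b$ is $O(\epsilon^2)$.

Write $\psi=\phi-2\pi$. The stress tensor has components
$$\Theta^{00}=\tfrac12(\psi_t^2+\psi_x^2)+U,\qquad \Theta^{01}=-\psi_t\psi_x,\qquad \Theta^{11}=\Theta^{00}-2U .$$
Choose a smooth even convex function $g_0$ with $g_0(x)=|x|/2$ for $|x|\ge1$. For $|s|\le V_0/2$ put $g=\lambda g_0((x-st)/\lambda)$ and
$$I_s(t)=\int g\,\Theta^{00}dx-\frac{1-s^2}4\int g_{xx}\psi^2dx-\frac{B\epsilon^2s^2t}{V_0},$$
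where $B$ is a large constant. Conservation of energy and evenness give
$$\dot I_s=MV+O(\epsilon^2).\tag{5.2}$$

Let $m$ be the energy in $|x-st|\le2\lambda$. The conservation laws give
$$\partial_t^2\int g\Theta^{00}dx=\int\big(g_{tt}\Theta^{00}+2g_{tx}\Theta^{01}+g_{xx}\Theta^{11}\big)dx,$$
and the field equation gives
$$\Theta^{11}-2s\Theta^{01}+s^2\Theta^{00}=(\psi_x+s\psi_t)^2+\tfrac14(1-s^2)\Box\psi^2+O(|\psi|^3).$$
The second term of $I_s$ cancels the contribution of $\partial_t^2\psi^2$. We discard the square, integrate $\partial_x^2\psi^2$ by parts, and use $|\psi|^2\lesssim m$ on the support of $g_{xx}$. This leaves
$$\ddot I_s\ge-C\Big(\frac{m^{3/2}}\lambda+\frac{V_0m}{\lambda^2}+\frac m{\lambda^3}\Big).\tag{5.3}$$

At each time choose $s$ to maximise $I_s$. By evenness, the $s$-derivative of the first term of $I_s$ is $O(\epsilon^2t)$. The second term is $O(\epsilon^2/\lambda)$. For large $B$ the maximiser therefore has $|s|\le V_0/4$.

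Take the second difference of $I_s$ at the maximiser, with step $3\lambda/t$. It is nonpositive. The first term contributes at least $\lambda m$ and the others contribute $O(\epsilon^2)$. Hence
$$m\lesssim\epsilon^2/\lambda .$$

There is a second bound at early times. For $t\le\epsilon^{-1.6}$ the energy $\tilde E$ changes by only $O(\epsilon^{2.4})\ll V_0^2$. Applying (2.2) to $\tilde\phi$ gives $m\lesssim V_0^2$ in this period.

Use the early bound for the last term of (5.3) when $t\le\epsilon^{-1.6}$, and the first bound everywhere else. Along the maximisers, the right-hand side of (5.3) is then bounded below by $-D(t)$, where $D$ may be taken continuous and
$$\int D\,dt\lesssim\frac{\epsilon^3}{V_0}+\epsilon^2+\frac{V_0}\Lambda+\frac{\epsilon^{3.6}}{V_0^2}=o(V_0).$$

At every time, $\max_sI_s+\iint D$ is touched from below by a $C^2$ function with nonnegative second derivative at that time. It is therefore convex, and the slopes of the touching functions are nondecreasing. By (5.2),
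$$V(t)\ge(1-o(1))V_0 .$$
The maximal interval is thus infinite. This proves part 3 and completes the theorem. ∎

### 5.4 Fringes in the $(\epsilon,v)$ plane

For large integers $n$ define $\epsilon_n$ by
$$T(\epsilon_n)+\delta=n\pi .$$
By (2.5), $\epsilon_n\sim(2\pi^2n^2\log n)^{-1}$ and $\epsilon_n/\epsilon_{n+1}-1\sim2/n$. The theorem gives
$$v_c(\epsilon_n)=\alpha\epsilon_n\Big[1+\frac{(-1)^n\sigma+o(1)}{\sqrt{n\pi}}\Big].$$
Since $n^{-1/2}\gg n^{-1}$, the value at each large even $n$ exceeds the values at both of its neighbours. The critical velocity therefore rises and falls infinitely often as $\epsilon\to0$.

Now fix a small $v$, and put $\epsilon_v=v/\alpha$ and $T_v=T(\epsilon_v)$. Fix any $\theta<1$ and consider those $\epsilon_n$ with
$$|\log(\epsilon_n/\epsilon_v)|\le\theta\sigma T_v^{-1/2}.$$
For these, $v_*(\epsilon_n)-v$ has sign $(-1)^n$ and magnitude much larger than $\epsilon_n^{1.3}$. The pair is recaptured for even $n$ and escapes for odd $n$. Counting these values with (2.5), the outcome changes at least
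$$(1-o(1))\,\frac\sigma\pi\sqrt{T_v}\;\asymp\;\Big(v\log\frac1v\Big)^{-1/4}$$
times as $\epsilon$ passes through a neighbourhood of $v/\alpha$.

## 6 Conclusions

We have determined the critical velocity of the deformed sine-Gordon model near its integrable point, including the first correction. The false vacuum forces the kinks to radiate twice, and the phase between the two emissions is set by the lifetime of the bubble. The correction decays only as $T^{-1/2}$ because the emission amplitude is nonzero at the mass threshold. The boundary between escape and recapture consequently has infinitely many fringes accumulating at $\epsilon=0$.

The theorem concerns velocities of order $\epsilon$, and it does not resolve the strip $|v-v_*|<\epsilon^{1.3}$. Recapture here means a further collision. Whether the pair then forms a bion or leaves through a resonance window remains open.

We have run no simulations, and the proof gives no explicit range of $\epsilon$. Equations (2.4), (2.9) and (3.1) contain no adjustable parameters, so a scan that is logarithmic in $\epsilon$ could test how far from the integrable point the fringes survive.
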